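\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{question}{Question}
\newcommand{\T}{{\rm T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\title{Spectral characterization of almost all balanced bipartite graphs with a pendant lollipop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a uniformly random bipartite graph with parts of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. Join a triangle to a vertex of the second part by a path of length $15$. We prove that, with probability tending to one, the resulting graph is determined among all graphs by its adjacency spectrum alone. Consequently at least $2^{n^2/4-O(n\log n)}$ graphs on $n$ vertices are determined by their spectrum. Up to lower order terms in the exponent, this is the square root of the number of all graphs.
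\end{abstract}

\noindent\textbf{Keywords:} Graph spectra; Determined by spectrum; Haemers' conjecture; Rational orthogonal matrix; Random bipartite graph\\
\noindent\textbf{Mathematics Subject Classification:} 05C50, 05C80, 60B20

\section{Introduction}

A graph is \emph{determined by its spectrum} (DS) if every graph with the same adjacency eigenvalues is isomorphic to it. G\"unthard and Primas~\cite{GP} asked in 1956 whether all graphs have this property. Collatz and Sinogowitz~\cite{CS} soon found a counterexample, and Schwenk~\cite{Sch} showed that the property fails for almost all trees. For graphs in general the opposite is expected: van Dam and Haemers~\cite{vDH} suggested, and Haemers~\cite{Hae} conjectured, that almost all graphs are DS.

The conjecture is open, and DS graphs are hard to find. There are $2^{(1/2-o(1))n^2}$ graphs on $n$ vertices, while the best published lower bound for the number of DS graphs is the following.

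\begin{theorem}[Koval and Kwan~\cite{KK}]\label{kk}
For some $c>0$, at least $e^{cn}$ graphs on $n$ vertices are DS.
\end{theorem}

The graphs in Theorem~\ref{kk} are explicit and very special. Koval and Kwan point out that going much further may need non-constructive methods, and they ask whether the DS property can be shown to be generic without describing the graphs that have it.

Much more is known about the \emph{generalized spectrum}, which consists of the spectra of a graph and of its complement. Wang and Xu~\cite{WX} observed that generalized cospectral controllable graphs are conjugate by a \emph{rational} orthogonal matrix $Q$, and Wang~\cite{Wang} derived an arithmetic criterion from the denominators of $Q$. Ji, Wang and Zhang~\cite{JWZ} proved that $Q$ splits into two blocks for signed bipartite graphs with irreducible characteristic polynomial, and deduced a criterion for signed trees; see~\cite{GWL} for an extension. Recently Xiang settled the generalized version of the conjecture.

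\begin{theorem}[Xiang~\cite{Xiang}]
Almost all graphs are determined by their generalized spectrum.
\end{theorem}

These arguments need two characteristic polynomials. With only one, $Q$ need not be rational, and there are no denominators to study. Our starting point is that a bipartite graph uses only half of the coefficients of its characteristic polynomial. A small non-bipartite attachment can write a second polynomial into the other half.

A \emph{random balanced bipartite graph} on $n$ vertices has parts $V_1,V_2$ of sizes $\lfloor n/2\rfloor,\lceil n/2\rceil$, and each pair in $V_1\times V_2$ is an edge independently with probability $1/2$. The \emph{lollipop} $L_s$ consists of a triangle and a path $v_0v_1\cdots v_s$ that meets the triangle only in $v_0$. For a vertex $v$ of a graph $H$, let $L_s(H,v)$ be obtained from $H$ and $L_s$ by identifying $v$ with $v_s$. This adds $s+2$ vertices to $H$. Our main theorem shows that the DS property is generic in this family.

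\begin{theorem}\label{main}
Fix an integer $s\ge15$ and a real number $c>0$. Let $H$ be a random balanced bipartite graph on $n$ vertices, with $n$ sufficiently large. With probability at least $1-n^{-c}$, the graph $L_s(H,v)$ is DS for every $v\in V_2$.
\end{theorem}

\begin{corollary}\label{count}
At least $2^{n^2/4-n\log_2n-O(n)}$ pairwise non-isomorphic graphs on $n$ vertices are DS.
\end{corollary}

\begin{corollary}\label{trianglefree}
Let $\omega(n)\to\infty$ arbitrarily slowly. Almost every labelled triangle-free graph on $n$ vertices is an induced subgraph of a DS graph with at most $n+\omega(n)$ vertices.
\end{corollary}

\begin{example}
The mechanism is already visible for $s=0$. Writing $\phi$ for the characteristic polynomial, we have
\[
\phi(L_0(H,v))=\big[(x^2-1)\phi(H)-2x\,\phi(H-v)\big]-2\phi(H-v).
\]
If $H$ is bipartite, then the bracket and the last term have opposite parities. So the left side determines both $\phi(H)$ and $\phi(H-v)$.
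\end{example}

Two things have to be proved. First, $\phi(H)$ and $\phi(H-v)$ typically determine $(H,v)$. Second, every graph cospectral with $L_s(H,v)$ is again a bipartite graph with a pendant $L_s$; this is where the path is needed. Theorem~\ref{main} does not settle Haemers' conjecture, and it does not show that $H$ itself is DS.

Several ideas come from earlier work. The passage from denominators to isotropic eigenvectors modulo primes goes back to~\cite{WX,Wang}. The plan of Section~3 is close to that of Xiang~\cite{Xiang}, who treats small primes by Fourier analysis, and large primes by listing repeated eigenvalues and testing them against an independent random vector. We also use the moment method of Wood~\cite{Wood}, the exposure argument for large primes of Nguyen and Wood~\cite{NW}, and the viewpoint of modules over a polynomial ring from Lvov and Van Werde~\cite{LVW}. Lemmas~\ref{container} and~\ref{anti} are in the spirit of the inverse Littlewood--Offord theorems in~\cite{TV,CMMM}. Exploring a graph step by step through its spectral moments is a technique of~\cite{KK}. The versions that we need are proved in full below.

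Section~2 collects notation and elementary facts. Section~3 proves a structure theorem for the rational orthogonal matrices associated with a random bipartite graph. Section~4 deduces Theorem~\ref{main} and its corollaries, and Section~5 lists open questions.

\section{Preliminaries}

We use standard facts on graph spectra from~\cite{BH}. Over any field we write $u\cdot w=\sum_iu_iw_i$, and we call $u$ \emph{isotropic} if $u\ne0$ and $u\cdot u=0$.

\begin{lemma}\label{linear}
Let $K$ be a field, $N$ a symmetric $m\times m$ matrix over $K$, and $E=\ker(N-\mu I)$ with $\mu\in K$.
\begin{enumerate}
\item \textup{(Odlyzko~\cite{Odl})} A uniformly random vector in $\{0,1\}^m$ is orthogonal to a given $r$-dimensional subspace of $K^m$ with probability at most $2^{-r}$.
\item Let $c\in K^m$ and $E'=\ker(N+cc^\T-\mu I)$. If $c$ is not orthogonal to $E$, then $\dim E'=\dim E-1$. Otherwise $E\subseteq E'$ and $\dim E'\le\dim E+1$.
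\item If $E$ contains an isotropic vector, then $\mu$ is a multiple root of $\det(yI-N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), orthogonality determines $r$ coordinates in terms of the others. In (2), suppose $z\in E$ and $z\cdot c\ne0$. Pairing $(N-\mu I)u=-(c\cdot u)c$ with $z$ gives $c\cdot u=0$ for all $u\in E'$, so $E'=E\cap c^\perp$. The other case is clear. In (3), if $E$ is spanned by an isotropic $u$, then $u\in E^\perp={\rm im}(N-\mu I)$, so there is a nontrivial Jordan block.
\end{proof}

\begin{lemma}\label{list}
Let $k$ be large and $1\le t\le k$. Let $f\in\Z[y]$ be monic of degree at most $k$, with all roots in $[0,k^2]$ and of multiplicity at most $t$. Then there are at most $k^4$ pairs $(p,\mu)$ such that $p$ is prime and $\mu\in\overline{\F}_p$ is a root of $f$ of multiplicity greater than $t$.
\end{lemma}

\begin{proof}
Put $g_a=\sum_{i=1}^ta^if^{(i)}/i!$, which lies in $\Z[y]$ for $a\in\Z$. At each complex root of $f$ this is a nonzero polynomial in $a$ of degree at most $t$. So for some integer $1\le a\le kt+1$ the resultant of $f$ and $g_a$ is nonzero. It is the product of the values of $g_a$ at the roots of $f$, so its absolute value is $\exp(O(k^2\log k))$. Each $p$ in question divides it and contributes at most $k$ pairs.
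\end{proof}

For a finite abelian group $U$, let $S(U)$ be the subgroup of $U\otimes U$ generated by the elements $g\otimes g$. Tensor products are over $\Z$.

\begin{lemma}\label{groups}
Let $U,U_1,U_2$ be abelian groups of orders $a,a_1,a_2$.
\begin{enumerate}
\item There are $a^{o(1)}$ abelian groups of order $a$, and $|\Aut U|\ge a^{-o(1)}|U\otimes U|$, as $a\to\infty$.
\item $|S(U)|=(a\,|U\otimes U|)^{1/2}$ and $|\Hom(U_1,U_2)|=|U_1\otimes U_2|\le a_1^{\log_2a_2}$.
\item $|U_1\otimes U_2|^2\le\dfrac{\gcd(a_1,a_2)}{{\rm lcm}(a_1,a_2)}\,|U_1\otimes U_1|\,|U_2\otimes U_2|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work one prime at a time. For $p$-groups of types $\lambda,\nu$, with conjugate partitions $\lambda',\nu'$, the tensor product and the group of homomorphisms both have order $p^{\sum_i\lambda_i'\nu_i'}$. Thus (3) follows from $\sum_i(\lambda_i'-\nu_i')^2\ge|\sum_i\lambda_i'-\sum_i\nu_i'|$. If $\lambda$ has $m_j$ parts equal to $j$, then $|\Aut U|=|U\otimes U|\prod_j\prod_{i\le m_j}(1-p^{-i})$; see~\cite[Chapter II]{Mac}. This is at least $4^{-d}|U\otimes U|$, where $d$ is the number of distinct parts, and $|U|\ge p^{d(d+1)/2}$. Together with the subexponential growth of the partition function, this gives (1). Finally, if $U$ is the direct sum of cyclic groups $\langle g_i\rangle$, then $S(U)$ is the direct sum of the cyclic groups generated by the $g_i\otimes g_i$ and the $g_i\otimes g_j+g_j\otimes g_i$ with $i<j$. This gives (2).
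\end{proof}

\noindent\textbf{Notation.}
A \emph{random} vector or matrix has independent entries uniform in $\{0,1\}$. In Sections~2 and~3 we fix an integer $C\ge10$, let $k$ be large, and put
\[
Y=k^C,\qquad R=\exp((\log k)^4),\qquad\tau=k^{0.9}.
\]
The letters $m,m'$ denote integers within $\sqrt k$ of $k$. Implied constants may depend on $C$. A \emph{point} is a pair $(K,\mu)$, where $K$ is $\overline\Q$ or some $\overline\F_p$ and $\mu\in K$. It is \emph{large} if the subring $\Z[\mu]$ of $K$ has more than $Y$ elements.

We write $\widehat U=\Hom(U,\mathbb R/\Z)$ and ${\rm e}(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to the nearest integer. Note that $|1+{\rm e}(\theta)|/2=|\cos\pi\theta|\le e^{-\|\theta\|^2}$. For $u\in U^m$, $g\in U$, a set $I$ of indices and a random vector $c$, Fourier inversion gives
\begin{equation}\label{fourier}
\Pr\Big(\sum_{i\in I}c_iu_i=g\Big)\le\Phi_I(u):=\frac1{|U|}\sum_{\chi\in\widehat U}\prod_{i\in I}|\cos\pi\chi(u_i)|.
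\end{equation}
We call $u\in U^m$ \emph{spread} if $\sum_i\|\chi(u_i)\|^2\ge\tau$ for every nonzero $\chi\in\widehat U$. By~\eqref{fourier},
\begin{equation}\label{spreadbound}
\Pr(c\cdot u=0)\le2/|U|\qquad\text{if $u$ is spread and }|U|\le R.
\end{equation}
For a subgroup $\Lambda\subseteq\Z^m$ of finite index, let $u_i$ be the image of the $i$th standard basis vector $e_i$ in $U=\Z^m/\Lambda$. We call $\Lambda$ \emph{spread} if $u$ is spread, and \emph{isotropic} if $\sum_iu_i\otimes u_i=0$ in $U\otimes U$.

\section{A structure theorem for $Q$}

For a rooted bipartite graph the relevant orthogonal matrix consists of two blocks $Q_1$ and $Q_2$, as in~\cite{JWZ}. The next theorem says that for a random graph both blocks are trivial.

\begin{theorem}\label{structure}
Let $l\in\{k-1,k\}$, let $[M\mid b]$ be a random $k\times(l+1)$ matrix with last column $b$, and put $N=MM^\T$. With probability at least $1-Y^{-1/3}$ the following hold.
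\begin{enumerate}
\item $M$ has rank $l$, and $W=[b,Nb,\dots,N^{k-1}b]$ is nonsingular.
\item If $Q_1,Q_2$ are rational orthogonal matrices such that $Q_1^\T MQ_2$ and $Q_1^\T b$ are integral, then $Q_1$ and $Q_2$ are signed permutation matrices.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{rooted}
Suppose that $[M\mid b]$ satisfies (1) and (2). Let $H$ be the bipartite graph with this biadjacency matrix, and let $v$ be the vertex of the column $b$. If $\phi(H')=\phi(H)$ and $\phi(H'-v')=\phi(H-v)$ for a graph $H'$ with a vertex $v'$, then some isomorphism from $H'$ to $H$ maps $v'$ to $v$.
\end{corollary}

\begin{proof}
The spectrum of $H'$ is symmetric, so $H'$ is bipartite. Let $[M'\mid b']$ be a biadjacency matrix of $H'$, of size $k'\times(l'+1)$, whose last column belongs to $v'$. Put $N'=M'M'^\T$ and $W'=[b',\dots,N'^{k-1}b']$. A Schur complement gives
\[
\phi(H)/\phi(H-v)=x-\sum_{j\ge0}(b^\T N^jb)\,x^{-2j-1},
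\]
and likewise for $H'$. Hence $W'^\T W'=W^\T W$ and $W'^\T N'W'=W^\T NW$. In particular $k'\ge k$. Since $H'-v'$ and $H-v$ are cospectral, $M'$ has rank $l$, so $l'\ge l$. As $k'+l'=k+l$, we get $k'=k$ and $l'=l$.

Now $Q_1=WW'^{-1}$ is rational and orthogonal, with $Q_1^\T b=b'$ and $Q_1^\T NQ_1=N'$. Thus $(Q_1M')(Q_1M')^\T=MM^\T$. Since $M$ has full column rank, $Q_1M'=MQ_2$ for a rational orthogonal $Q_2$. By (2), $Q_1$ and $Q_2$ are signed permutation matrices. Taking entrywise absolute values in $M'=Q_1^\T MQ_2$ and $b'=Q_1^\T b$ gives the isomorphism.
\end{proof}

The proof of Theorem~\ref{structure} takes six lemmas. An \emph{invariant pair} of an integer $m\times m'$ matrix $M$ is a pair of subgroups $\Lambda_1\subseteq\Z^m$, $\Lambda_2\subseteq\Z^{m'}$ of finite index with $M^\T\Lambda_1\subseteq\Lambda_2$ and $M\Lambda_2\subseteq\Lambda_1$. Let $U_1,U_2$ be the quotients, and let $u\in U_1^m$, $w\in U_2^{m'}$ be the images of the standard bases. Invariance means that
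\begin{equation}\label{inv}
Mw=\alpha(u),\qquad M^\T u=\beta(w)
\end{equation}
for some homomorphisms $\alpha:U_1\to U_2$ and $\beta:U_2\to U_1$, applied coordinatewise. We call $M$ \emph{good} if both members are spread in every invariant pair whose two indices are at most $R$. The first two lemmas show that a random matrix is good.

\begin{lemma}\label{container}
Let $|U|\le R$. To each $u\in U^m$ whose coordinates generate $U$ one can assign a set $I(u)$ of $O(\log R)$ indices such that $\Phi(u):=\Phi_{I(u)}(u)$ satisfies
\[
\sum_u\Phi(u)^m\le e^{o(k)}\,1.01^m,\qquad\sum_{u\text{ not spread}}\Phi(u)^m\le e^{o(k)}\,0.9^m.
\]
\end{lemma}

\begin{proof}
Given $I$, put $f(\chi)=\prod_{i\in I}|\cos\pi\chi(u_i)|$, and let $\E_f$ denote the average over $\widehat U$ with weights $f$. The function $\sigma(g)=(\E_f\sin^2\pi\chi(g))^{1/2}$ on $U$ is even and subadditive. Put $\varepsilon=0.01$.

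Start with a set $I$ of at most $\log_2R$ indices whose coordinates generate $U$. As long as $\sigma(u_i)>\varepsilon$ for some $i\notin I$, add such an $i$ to $I$. This multiplies $\Phi_I(u)$ by $\E_f|\cos\pi\chi(u_i)|\le(1-\varepsilon^2)^{1/2}$. Since $1/R\le\Phi_I(u)\le1$, the process stops after $O(\log R)$ steps, and this defines $I(u)$.

There are $e^{o(k)}$ choices for $I=I(u)$ and $(u_i)_{i\in I}$. Fix one. It determines $f$, $\sigma$, $\Phi=\Phi(u)$ and the sets $X_t=\{g:\sigma(g)\le t\varepsilon\}$. All remaining coordinates of $u$ lie in $X_1$. We have $\E_f\cos2\pi\chi(g)=1-2\sigma(g)^2$, and Parseval's identity gives
\[
\sum_{g\in U}|\E_f\,{\rm e}(\chi(g))|^2=|U|\,\frac{\sum_\chi f(\chi)^2}{(\sum_\chi f(\chi))^2}\le\frac1\Phi.
\]
Hence $|X_3|\Phi\le(1-18\varepsilon^2)^{-2}<1.01$, which proves the first bound.

Suppose now that $\sum_i\|\chi_0(u_i)\|^2<\tau$ for some $\chi_0\ne0$. All but at most $64\tau$ of the remaining coordinates lie in $X=\{g\in X_1:\|\chi_0(g)\|\le1/8\}$. There are $e^{o(k)}$ choices for $\chi_0$ and for the positions and values of the exceptional coordinates. So it suffices to prove $|X|\Phi\le0.9$.

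Assume the contrary, and put $V=X+X$. For $g,h\in V$, the sets $g+X$ and $h+X$ each fill more than half of $X_3$. They intersect, so $g-h\in V$, and $V$ is a subgroup. The subgroup $\chi_0(V)$ of $\mathbb R/\Z$ lies in $[-1/4,1/4]$, so it is trivial. Thus $V\ne U$, and $u_i\notin V$ for some $i\in I$.

Average the inequality $\sigma(g)^2\le4\varepsilon^2$ over $g\in V$. This shows that the annihilator $V^\perp\subseteq\widehat U$ carries at least a fraction $1-8\varepsilon^2$ of the weight $f$. The average of $\cos^2\pi\chi(u_i)$ over $V^\perp$ is $1/2$. Therefore
\[
(1-8\varepsilon^2)|U|\Phi\le\sum_{\chi\in V^\perp}|\cos\pi\chi(u_i)|\le\frac{|U|}{\sqrt2\,|V|}.
\]
So $|X|\Phi\le|V|\Phi<0.71$, a contradiction.
\end{proof}

\begin{lemma}\label{good}
A random $m\times m'$ matrix $M$ is good with probability at least $1-0.95^k$.
\end{lemma}

\begin{proof}
There are $e^{o(k)}$ choices of $U_1,U_2,\alpha,\beta$ with $|U_1|,|U_2|\le R$. Fix them, and fix generating vectors $u,w$. Put $I=I(u)$. Reveal first the rows of $M$ outside $I$. By~\eqref{fourier}, each satisfies its equation in $Mw=\alpha(u)$ with probability at most $\Phi(w)$. Given these rows, each column satisfies its equation in $M^\T u=\beta(w)$ with probability at most $\Phi(u)$, independently of the others. So~\eqref{inv} has probability at most
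\[
\Phi(w)^{m-|I|}\Phi(u)^{m'}\le e^{o(k)}\Phi(u)^m\Phi(w)^{m'},
\]
where we used $\Phi\ge1/R$. By Lemma~\ref{container}, the sum over all $(u,w)$ that are not both spread is at most $e^{o(k)}(0.9\cdot1.01)^k$.
\end{proof}

Goodness concerns only small finite quotients, but it controls eigenvectors over all fields.

\begin{lemma}\label{anti}
Let $M$ be a good $m\times m'$ matrix with entries in $\{0,1\}$. Let $(K,\mu)$ be a large point, and let $u\in K^m$ be an eigenvector of $N=MM^\T$ with eigenvalue $\mu$. Then $\Pr(c\cdot u=0)\le2/Y$ for a random vector $c$.
\end{lemma}

\begin{proof}
The group $\Lambda=\{z\in\Z^m:z\cdot u=0\}$ is $N$-invariant. Its quotient is the additive group generated by the coordinates of $u$. Since $\mu u=Nu$, this is a nonzero $\Z[\mu]$-submodule of $K$. So $\Lambda$ has index greater than $Y$, possibly infinite.

Suppose that $\Pr(c\in\Lambda)>2/Y$. Let $D$ be a maximal set of indices such that the subset sums of $(u_i)_{i\in D}$ are distinct, and put $t=|D|$. Then $\Pr(c\in\Lambda)\le2^{-t}$, so $t<\log_2Y$. By maximality, for every $i\notin D$ the group $\Lambda$ contains a vector $z_i=e_i-\sum_{j\in D}\epsilon_{ij}e_j$ with $\epsilon_{ij}\in\{0,\pm1\}$.

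Let $\Gamma_j$ be generated by the vectors $N^iz$ with $0\le i\le j$ and $z\in\Lambda\cap\{0,\pm1\}^m$. Their union $\Gamma$ is an $N$-invariant subgroup of $\Lambda$. The group $\Z^m/\Gamma_0$ is generated by $t$ elements. The ranks of the $\Gamma_j$ increase strictly until they become constant, so $\Gamma_t$ and $\Gamma$ have the same rank.

If this rank is less than $m$, put $\Lambda_1=\Gamma+Y\Z^m$; its index lies between $Y$ and $Y^t$. Otherwise put $\Lambda_1=\Gamma$, which has index greater than $Y$. In this case, reduce the generators of $\Gamma_t$ modulo the $z_i$. We obtain vectors that span a subgroup of finite index in $\Z^D$ and have entries of absolute value at most $k^{3t+2}$. By Hadamard's inequality, $\Lambda_1$ has index at most $(\sqrt t\,k^{3t+2})^t=\exp(O((\log k)^3))$.

In both cases $\Lambda_1$ is $N$-invariant and its index lies in $[Y,R]$. It forms an invariant pair with $\Lambda_2=\{z\in\Z^{m'}:Mz\in\Lambda_1\}$, whose index is no larger. So $\Lambda_1$ is spread. Every $\{0,1\}$-vector in $\Lambda$ lies in $\Lambda_1$, and~\eqref{spreadbound} gives $\Pr(c\in\Lambda)\le2/Y$, a contradiction.
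\end{proof}

We can now exclude all large points simultaneously.

\begin{lemma}\label{large}
In the setting of Theorem~\ref{structure}, the following hold with probability $1-O(k^5/Y)$.
\begin{enumerate}
\item[(a)] $M$ has rank $l$ and $W$ is nonsingular.
\item[(b)] For no large point $(\overline\F_p,\mu)$ with $\mu\ne0$ does $\ker(N-\mu I)$ contain an isotropic vector orthogonal to $b$.
\item[(c)] For no prime $p>Y$ is there an isotropic $u\in\F_p^k$ with $M^\T u=0$ and $b\cdot u=0$, or an isotropic $w\in\F_p^l$ with $Mw=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=\lceil\log_2Y\rceil$. Let $c_1,c_2,\dots$ be independent random vectors of length $m\in\{k-1,k\}$, and put $M_j=[c_1,\dots,c_j]$ and $N_j=M_jM_j^\T$. Suppose that $M_j$ determines a list of $O(k^4)$ nonzero subspaces, each contained in $\ker(N_j-\mu I)$ for some large point. Suppose also that either all of them have dimension at least $d$, or $|j-k|\le\sqrt k$. By Lemma~\ref{linear}(1) in the first case, and by Lemmas~\ref{good} and~\ref{anti} in the second, $c_{j+1}$ is orthogonal to none of them, except with probability $O(k^4/Y)$. We use this for $O(k)$ lists, and assume that no exception occurs.

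\medskip\noindent\textbf{Step 1: the eigenvalue zero.}
Take $m=k-1$, and let $z_j(K)$ be the dimension of $\ker M_j^\T$ over $K$. We claim that $z_j(\Q)=m-j$ for $j\le m$, and that $z_j(\F_p)\le m-j+1$ for all $p>Y$ and $j\le m+1$. This is clear for $j=0$. At step $j\le m$, list the kernel over $\Q$ if it is nonzero, and list the kernels over those $\F_p$ with $p>Y$ and $z_j(\F_p)>m-j$. These primes divide a fixed nonzero minor of $M_j$, so there are at most $k^2$ of them. The listed kernels have dimension at least $m-j$, so the list is of the required kind. They lose one dimension at the next step, and the other kernels do not grow. This proves the claim. Taking $j=k$, a random $(k-1)\times k$ matrix has rank $k-1$ over $\Q$ and over every $\F_p$ with $p>Y$.

Now let $S=[S_0\mid c]$ be a random $k\times k$ matrix. By the above, one primitive integer vector $z$ spans $\ker S_0^\T$ over all these fields. Its entries are at most $k!$ in absolute value, so at most $k^2$ primes divide $z\cdot z$. List the line spanned by $z$ over $\Q$ and modulo each such prime $p>Y$. The last column $c$ is orthogonal to none of these lines. So $S$ is nonsingular, and $\ker S^\T$ contains no isotropic vector over any $\F_p$ with $p>Y$. By symmetry, neither does $\ker S$.

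Apply this to $S=M$ if $l=k$, and to $S=[M\mid b]$ if $l=k-1$; in the latter case $Mw=0$ gives $S\binom w0=0$. We obtain (c) and that $M$ has rank $l$.

\medskip\noindent\textbf{Step 2: the nonzero eigenvalues.}
Take $m=k$, $M_l=M$ and $c_{l+1}=b$. For a large point with $\mu\ne0$, put $r_j=\dim\ker(N_j-\mu I)$. Put $t_j=\min\{d+1,\max\{1,l-1-j\}\}$. We claim that for $0\le j\le l$,
\begin{equation}\label{rj}
r_j\le t_j\ \text{ in characteristic }0,\qquad r_j\le t_j+2\ \text{ in positive characteristic}.
\end{equation}
This is clear for $j=0$. At step $j<l$, list the kernels with $r_j\ge\max\{1,t_j-1\}$ in characteristic $0$, and those with $r_j>t_j$ in positive characteristic. There are at most $k$ of the former. There are at most $k^4$ of the latter, by Lemma~\ref{list} applied to $\det(yI-N_j)$ with its factors $y$ removed. If $t_j=d+1$, all listed kernels have dimension at least $d$; otherwise $|j-k|\le d+2$. By Lemma~\ref{linear}(2), listed kernels lose one dimension and the others gain at most one. Hence $r_{j+1}\le\max\{1,t_j-1\}\le t_{j+1}$ in characteristic $0$, and $r_{j+1}\le t_j+1$ in positive characteristic. This proves~\eqref{rj}.

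Since $t_{l-2}=t_{l-1}=t_l=1$, the nonzero eigenvalues of $N_{l-1}$ and $N_l$ in characteristic $0$ are simple, and $r_{l-1},r_l\le2$ in positive characteristic. At step $j=l-1$, add to the list all kernels in positive characteristic that are spanned by one isotropic vector. By Lemmas~\ref{linear}(3) and~\ref{list}, there are at most $k^4$ of them.

If $r_l=2$, then $r_{l-1}=1$ and the kernel at step $l-1$ was not listed. That kernel is therefore spanned by a non-isotropic vector, and by Lemma~\ref{linear}(2) it is contained in the kernel at step $l$. A nonzero binary quadratic form vanishes on at most two lines. So each $\ker(N-\mu I)$ under consideration contains at most two isotropic lines, and by Lemmas~\ref{linear}(3) and~\ref{list} there are at most $2k^4$ such lines in all.

At step $j=l$, list these lines and all eigenspaces of $N$ over $\overline\Q$. The latter are one-dimensional, as zero has multiplicity $k-l\le1$. The vector $b$ is orthogonal to none of them. This gives (b) and the nonsingularity of $W$.
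\end{proof}

The remaining points are handled by a first moment calculation. It needs the probability of~\eqref{inv} up to a constant factor.

\begin{lemma}\label{twosided}
Let $|U_1|,|U_2|\le R$, and let $u\in U_1^k$ and $w\in U_2^l$ be spread. For a random $k\times l$ matrix $M$, the pair $(M^\T u,Mw)$ takes any given value with probability at most
\[
2\,|U_1\otimes U_2|\,|U_1|^{-l}|U_2|^{-k}.
\]
\end{lemma}

\begin{proof}
For $\xi\in\widehat U_2^{\,k}$ and $\eta\in\widehat U_1^{\,l}$, put $\theta_{ij}=\xi_i(w_j)+\eta_j(u_i)$ and $\mathcal E(\xi,\eta)=\sum_{i,j}\|\theta_{ij}\|^2$. By Fourier inversion it suffices to prove $\sum_{\xi,\eta}e^{-\mathcal E(\xi,\eta)}\le2|U_1\otimes U_2|$. The terms with $\mathcal E>k^{1.2}$ contribute at most $R^{2k}e^{-k^{1.2}}=o(1)$.

Suppose $\mathcal E\le k^{1.2}$, and let $J=\{j:\sum_i\|\theta_{ij}\|^2\le k^{0.4}\}$. At most $k^{0.8}$ indices lie outside $J$, so
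\begin{equation}\label{half}
\sum_{j\in J}\|\chi(w_j)\|^2\ge\tau/2\qquad\text{for all nonzero }\chi\in\widehat U_2.
\end{equation}
Every $g\in U_2$ is a sum of at most $k^{0.2}$ of the $w_j$ with $j\in J$. Indeed, select each $j\in J$ independently with probability $\rho=k^{-0.85}$. We have $|1-\rho+\rho\,{\rm e}(\theta)|\le e^{-4\rho\|\theta\|^2}$. By~\eqref{half} and Fourier inversion, the selected $w_j$ sum to $g$ with probability at least $1/R-e^{-2k^{0.05}}$. This exceeds the probability of selecting more than $k^{0.2}$ indices, which is at most $e^{-k^{0.2}}$.

Consider a relation $\sum\pm w_j=0$ with at most $3k^{0.2}$ terms, all indexed by $J$. The corresponding character $\chi=\sum\pm\eta_j$ satisfies $\chi(u_i)=\sum\pm\theta_{ij}$. By the triangle inequality, $(\sum_i\|\chi(u_i)\|^2)^{1/2}\le3k^{0.4}<\sqrt\tau$, so $\chi=0$. It follows that sending each sum $\sum w_j$ of at most $k^{0.2}$ terms to $\sum\eta_j$ is a well-defined homomorphism $\gamma:U_2\to\widehat U_1$, with $\gamma(w_j)=\eta_j$ for $j\in J$. Put
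\[
\eta_j'=\eta_j-\gamma(w_j),\qquad\xi_i'(g)=\xi_i(g)+\gamma(g)(u_i).
\]
Then $\theta_{ij}=\xi_i'(w_j)+\eta_j'(u_i)$, and $\eta_j'=0$ for $j\in J$.

By~\eqref{half}, each $i$ with $\xi_i'\ne0$ contributes at least $\tau/2$ to $\mathcal E$ through the columns in $J$. So there are at most $2k^{0.3}$ such $i$. Since $u$ is spread, each $j$ with $\eta_j'\ne0$ then contributes at least $\tau/2$ through the rows with $\xi_i'=0$. These contributions involve disjoint sets of entries. Hence $\mathcal E$ is at least $\tau/2$ times the number of nonzero coordinates of $(\xi',\eta')$. As $(\gamma,\xi',\eta')$ determines $(\xi,\eta)$, the terms with $\mathcal E\le k^{1.2}$ sum to at most
\[
|\Hom(U_2,\widehat U_1)|\,(1+Re^{-\tau/2})^{k+l}=(1+o(1))\,|U_1\otimes U_2|.\qedhere
\]
\end{proof}

\begin{lemma}\label{moment}
In the setting of Theorem~\ref{structure}, with probability $1-Y^{-1/2+o(1)}$ there is no invariant pair $(\Lambda_1,\Lambda_2)$ of $M$ such that both members are spread and isotropic, $b\in\Lambda_1$, and the two indices satisfy $Y<a_1a_2\le Y^3$.
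\end{lemma}

\begin{proof}
We first count isotropic subgroups of $\Z^m$ with a given quotient $U$ of order at most $R$. A nonzero character of $S(U)$ is the restriction of a bilinear form $B:U\times U\to\mathbb R/\Z$ for which $q(g)=B(g,g)$ is not identically zero. For uniform $g,h\in U$,
\[
|\E_g\,{\rm e}(q(g))|^2=\E_h\big[{\rm e}(q(h))\,\E_g\,{\rm e}(B(g,h)+B(h,g))\big].
\]
If $B(g,h)+B(h,g)$ is not identically zero, the inner average vanishes for $h$ outside a proper subgroup, so the right side is at most $1/2$. Otherwise $q$ is a nonzero character and the left side is $0$. Hence a uniform $u\in U^m$ satisfies $\sum_iu_i\otimes u_i=0$ with probability at most $|S(U)|^{-1}+2^{-m/2}\le2/|S(U)|$. So there are at most $2|U|^m/(|S(U)|\,|\Aut U|)$ isotropic subgroups with quotient isomorphic to $U$.

Fix $U_1,U_2$ of orders $a_1,a_2$. There are $|U_1\otimes U_2|^2$ choices of $(\alpha,\beta)$ in~\eqref{inv}, and $b$ is independent of $M$. By Lemma~\ref{twosided} and~\eqref{spreadbound}, the expected number of pairs in question with these quotients is at most
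\[
\frac{16\,|U_1\otimes U_2|^3\,a_1^{k-l-1}a_2^{l-k}}{|S(U_1)|\,|S(U_2)|\,|\Aut U_1|\,|\Aut U_2|}.
\]
Put $g=\gcd(a_1,a_2)$ and $h={\rm lcm}(a_1,a_2)$. The factor $a_1^{k-l-1}a_2^{l-k}$ equals $1/a_1$ or $1/a_2$, so it is at most $1/g$. By Lemma~\ref{groups}, the expectation is at most
\[
h^{o(1)}\,(g/h)^{3/2}\,(gh)^{-1/2}\,g^{-1}=h^{-2+o(1)}.
\]
Each $h$ arises from $h^{o(1)}$ pairs $(U_1,U_2)$, and $a_1a_2>Y$ forces $h>Y^{1/2}$. Summing over $h$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
Assume that $M$ is good and that the conclusions of Lemmas~\ref{large} and~\ref{moment} hold. Since $C\ge10$, this has probability at least $1-Y^{-1/3}$. Part (1) is Lemma~\ref{large}(a). Let $Q_1,Q_2$ be as in (2), and put
\[
\Lambda_1=\Z^k\cap Q_1\Z^k,\qquad\Lambda_2=\Z^l\cap Q_2\Z^l.
\]
This is an invariant pair, and $b\in\Lambda_1$. We use the notation of~\eqref{inv}.

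Both members are isotropic. To see this for $\Lambda_1$, note that a character of $U_1\otimes U_1$ is given by a rational matrix $\Theta$ with $\Theta\Lambda_1\subseteq\Z^k$ and $\Theta^\T\Lambda_1\subseteq\Z^k$. Its value at $\sum_iu_i\otimes u_i$ is $\tr\Theta$ modulo $1$. The columns of $\Theta$ lie in the dual lattice $\Lambda_1^*=\Z^k+Q_1\Z^k$. After subtracting an integer matrix, we may assume that they lie in $Q_1\Z^k$. Then $\Theta\Lambda_1\subseteq\Lambda_1$, so $\tr\Theta$ is an integer. The same argument applies to $\Lambda_2$.

Make $U=U_1\oplus U_2$ a $\Z[y]$-module by letting $y$ act as $MM^\T$ on $U_1$ and as $M^\T M$ on $U_2$. The map $\delta$ given by $\alpha$ on $U_1$ and by $\beta$ on $U_2$ satisfies $\delta^2=y$. Let $\m$ be a maximal ideal of $\Z[y]$ with $U/\m U\ne0$. Put $F=\Z[y]/\m$, and let $\mu\in F$ be the image of $y$. We claim that $|F|\le Y$. Suppose not.

\medskip\noindent\textbf{Case 1:} $\mu\ne0$. Then $\delta$ is invertible on $U/\m U$, so $U_1/\m U_1\ne0$, and there is a surjection of $\Z[y]$-modules $U_1\to F$. The image $\bar u\in F^k$ of $u$ is nonzero and satisfies $N\bar u=\mu\bar u$ and $b\cdot\bar u=0$. Applying the multiplication map $F\otimes F\to F$ to $\sum_i\bar u_i\otimes\bar u_i=0$ gives $\bar u\cdot\bar u=0$. This contradicts Lemma~\ref{large}(b).

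\medskip\noindent\textbf{Case 2:} $\mu=0$. Then $F=\F_p$ with $p>Y$, and $\delta$ is nilpotent on $U/\m U$, hence not surjective. So there is a nonzero homomorphism $U_1\to\F_p$ vanishing on $\beta(U_2)$, or a nonzero homomorphism $U_2\to\F_p$ vanishing on $\alpha(U_1)$. By~\eqref{inv}, the image of $u$, respectively $w$, is an isotropic vector excluded by Lemma~\ref{large}(c).

\medskip
This proves the claim. Take a maximal chain of invariant pairs from $(\Z^k,\Z^l)$ down to $(\Lambda_1,\Lambda_2)$. The quotient of two consecutive pairs has two components, and one of them contains a nonzero element $g$ killed by some $\m$ as above. By maximality of the chain, $g$ and $\delta g$ generate this quotient over $\Z[y]$. So it has at most $Y^2$ elements.

If $|U|>Y$, then some pair in the chain has indices with $Y<a_1a_2\le Y^3$. Its members contain $\Lambda_1$ and $\Lambda_2$, so they are isotropic and the first contains $b$. They are spread because $M$ is good. This contradicts Lemma~\ref{moment}.

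Hence $|U|\le Y$, and $\Lambda_1,\Lambda_2$ are spread. A column $q$ of $Q_1$ defines a character $\chi(z)=z\cdot q$ of $U_1$ with $\sum_i\|\chi(u_i)\|^2\le\sum_iq_i^2=1<\tau$. So $\chi=0$, which means that $q$ is integral. The same holds for $Q_2$. An integral orthogonal matrix is a signed permutation matrix.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Fix $s\ge15$; implied constants may now depend on $s$. Call a bipartite graph $H$ on $n$ vertices \emph{typical} if
\[
\max_z|\deg z-n/4|\le n^{2/3},\qquad\sum_z(\deg z-n/4)^2\le0.13\,n^2,\qquad\lambda_2(H)\le n^{2/3},
\]
where $\lambda_1\ge\lambda_2\ge\cdots$ are the eigenvalues. A random balanced bipartite graph is typical with probability $1-e^{-\Omega(n^{1/3})}$. The first condition follows from Hoeffding's inequality. The second follows from Bernstein's inequality, applied in each part, since the sum has mean $(1+o(1))n^2/8$. For the third, $\lambda_2(H)$ is at most the norm of the centered biadjacency matrix, which is $O(\sqrt n)$ except with probability $e^{-n}$. See~\cite[Chapters 2 and 4]{Ver} for these inequalities.

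In the next three lemmas $n$ is large, $H$ is typical, $G=L_s(H,v)$, and $G'$ is any graph cospectral with $G$. We first show that $G'$ has hardly more vertices of small degree than $G$.

\begin{lemma}\label{budget}
At most $s+4$ vertices of $G'$ have degree at most $\sqrt n$. Any $s+21$ vertices of $G'$ have degree sum greater than $2n+\sqrt n$.
\end{lemma}

\begin{proof}
Let $\bar d=(1/4+o(1))n$ be the average degree of $H$, and let $A=A(G)$ be the adjacency matrix of $G$. Let $x$ be the unit vector that is constant on $H$ and zero elsewhere. Then $x^\T Ax=\bar d$ and $x^\T A^2x-\bar d^2\le0.13n+1$. Also $\lambda_2(G)\le\lambda_2(H)+3$, since $L_s$ has maximum degree $3$. The matrix $(A-\lambda_1(G)I)(A-\lambda_2(G)I)$ is positive semidefinite. Evaluating it at $x$ gives
\[
\lambda_1(G)\le\bar d+\frac{x^\T A^2x-\bar d^2}{\bar d-\lambda_2(G)}\le\bar d+0.52+o(1).
\]
The graph $G'$ has $n+s+2$ vertices and more than $n\bar d/2$ edges. Delete $q\le s+21$ vertices with degree sum $D$. The average degree of the remaining graph is at most $\lambda_1(G')=\lambda_1(G)$, so
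\[
\lambda_1(G)\ge\frac{n\bar d-2D}{n+s+2-q}=\bar d+\frac{q-s-2}4-\frac{2D}n+o(1).
\]
Hence $q\le s+4.1+8D/n$. Taking $q=s+5$ and $q=s+21$ gives the two assertions.
\end{proof}

Say that a graph has property $P_i$ if it has exactly one triangle $T$, has no other odd cycle of length at most $2i+3$, and the vertices within distance $i$ of $T$ induce a copy of $L_i$. The graph $G$ has $P_i$ for $0\le i\le s$.

\begin{lemma}\label{walks}
Let $F$ have property $P_i$, and put $\ell=2i+5$. Let $\nu$ be the number of vertices at distance $i+1$ from $T$, and let $\kappa$ be the number of cycles of length $\ell$. Then
\[
\tr A(F)^\ell=\tr A(L_i)^\ell+2\ell(\nu+\kappa).
\]
\end{lemma}

\begin{proof}
The closed walks of length $\ell$ inside $L_i$ give the first term. Consider one that leaves $L_i$. The edges it traverses an odd number of times form a graph with even degrees and an odd number of edges. So they contain an odd cycle, which is either $T$ or a cycle of length $\ell$. In the second case the walk goes once around that cycle, and there are $2\ell\kappa$ such walks.

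In the first case the walk uses the three edges of $T$, and at least $2(i+1)$ other steps to reach a vertex $z$ at distance $i+1$ from $T$ and return. So it goes once around $T$ and makes one excursion to $z$ along shortest paths. The shortest path from $T$ to $z$ is unique; for $i=0$ this holds because $T$ is the only triangle. This gives $2\ell$ walks for each $z$.
\end{proof}

\begin{lemma}\label{force}
$G'$ is isomorphic to $L_s(H',v')$ for some bipartite graph $H'$ and some vertex $v'$.
\end{lemma}

\begin{proof}
Since $\tr A(G')^3=6$, the graph $G'$ has property $P_0$. Suppose that it has $P_i$ with $i<s$. Applying Lemma~\ref{walks} to $G$ and $G'$ gives $\nu+\kappa=1$ for $G'$. If $\nu=1$, then $G'$ has $P_{i+1}$. If $\nu=0$, then $L_i$ is a component of $G'$.

We shall use a standard observation. If $Z$ is a shortest odd cycle in a triangle-free graph, then every vertex has at most two neighbours on $Z$. Indeed, a chord, or a vertex outside $Z$ with three neighbours on it, would give a shorter odd cycle. So the degrees of the vertices of $Z$ sum to at most twice the order of that graph.

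\medskip\noindent\textbf{Case 1:} some $L_i$ with $i<s$ is a component of $G'$. Call a vertex \emph{light} if its degree is at most $\sqrt n$, and \emph{heavy} otherwise. Lemma~\ref{walks} applied to $G$ gives
\begin{equation}\label{odd}
\tr A(G')^\ell=O(1)\ \text{ for odd }\ell\le2s+3,\qquad\tr A(G')^{2s+5}\ge\deg_Hv\ge n/5.
\end{equation}
By Lemma~\ref{budget}, only $O(1)$ closed walks of length $2s+5$ avoid the heavy vertices. So some component containing a heavy vertex is not bipartite. This component is not $L_i$, so it is triangle-free. Let $Z$ be a shortest odd cycle in it, of length $g\ge5$, and let $h$ be the distance from $Z$ to the nearest heavy vertex.

Starting at that vertex, walk to $Z$, around $Z$ and back, and then to a neighbour and back. This gives more than $\sqrt n$ closed walks of length $g+2h+2$. By~\eqref{odd}, $g+2h\ge2s+3$.

If $h\ge1$, then the vertices of $Z$, the $h-1$ inner vertices of a shortest path to a heavy vertex, and the vertices of $T$ are all light. Their number is $g+h+2\ge s+6$, contrary to Lemma~\ref{budget}. If $h=0$, then $g\ge2s+3\ge s+18$. The vertices of $T$ together with $s+18$ vertices of $Z$ have degree sum at most $2n+O(1)$, again contrary to Lemma~\ref{budget}. So this case is impossible.

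\medskip\noindent\textbf{Case 2:} $G'$ has property $P_s$. Then $G'=L_s(H',v')$ for a triangle-free graph $H'$ on $n$ vertices. Suppose that $H'$ has an odd cycle, and let $Z$ be a shortest one. Its length is at least $2s+5\ge19$. The $s+2$ vertices outside $H'$ together with $19$ vertices of $Z$ have degree sum at most $2n+O(1)$. This contradicts Lemma~\ref{budget}, so $H'$ is bipartite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $k=\lfloor n/2\rfloor$ and $l=\lceil n/2\rceil-1$, and choose $C\ge10$ with $C/3>c+2$. With probability at least $1-n^{-c}$, the graph $H$ is typical, and for every $v\in V_2$ the conclusions of Theorem~\ref{structure} hold when $b$ is the column of $v$. Assume this.

Let $G'$ be cospectral with $G=L_s(H,v)$. By Lemma~\ref{force}, $G'\cong L_s(H',v')$ with $H'$ bipartite. The edge $v_{s-1}v$ is a bridge of $G$, so
\[
\phi(G)=\phi(L_{s-1})\phi(H)-\phi(L_{s-2})\phi(H-v),
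\]
and likewise for $G'$. Put $f=\phi(H)-\phi(H')$ and $g=\phi(H-v)-\phi(H'-v')$. Then $\phi(L_{s-1})f=\phi(L_{s-2})g$. As $H$ and $H'$ are bipartite, one of $f,g$ is an even polynomial and the other is odd. If they were nonzero, then $\phi(L_{s-2})/\phi(L_{s-1})=f/g$ would be an odd function. But
\[
\frac{\phi(L_{s-2})}{\phi(L_{s-1})}=\sum_{j\ge0}\omega_j\,x^{-j-1},
\]
where $\omega_j$ counts closed walks of length $j$ at $v_{s-1}$ in $L_{s-1}$, and $\omega_{2s+1}>0$. So $f=g=0$. Corollary~\ref{rooted} now gives $(H',v')\cong(H,v)$, and hence $G'\cong G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{count}]
Apply Theorem~\ref{main} with $s=15$ to bipartite graphs on $n-17$ vertices, with a fixed vertex $v$. This gives at least $2^{\lfloor(n-17)^2/4\rfloor-1}$ labelled DS graphs on $n$ vertices. Each isomorphism class contains at most $n!$ of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{trianglefree}]
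Erd\H os, Kleitman and Rothschild~\cite{EKR} proved that almost all labelled triangle-free graphs are bipartite. Choose uniformly a pair consisting of a bipartite graph on $n$ labelled vertices and a proper $2$-colouring of it. There are $\binom na2^{a(n-a)}$ pairs with class sizes $a$ and $n-a$. So the sizes differ by $t$ with probability $O(2^{-t^2/4})$. Given the colouring, the edges between the classes are independent and uniform. With probability $1-o(1)$ the graph is connected and has exactly two colourings. It therefore suffices to prove the assertion in this model.

With probability $1-o(1)$ we have $t\le\min\{\omega(n)-17,\,n\}$. Add $t$ vertices with random neighbourhoods to the smaller class. Given the colouring, the result is a random balanced bipartite graph on $n+t$ vertices. Now apply Theorem~\ref{main} with $s=15$.
\end{proof}

\begin{remark}
Theorem~\ref{structure} allows arbitrary integer entries in $Q_1^\T MQ_2$ and $Q_1^\T b$. The proof of Corollary~\ref{rooted} therefore also shows that any rooted signed bipartite graph with the same two polynomials as $(H,v)$ is isomorphic to it up to switching. Lemma~\ref{force}, in contrast, counts walks without cancellation and applies only to unsigned graphs.
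\end{remark}

\section{Conclusions and Future Work}

We have shown that seventeen extra vertices make almost every balanced bipartite graph DS. Haemers' conjecture predicts $2^{(1/2-o(1))n^2}$ DS graphs on $n$ vertices, and we obtain half of this exponent. The method relies on the symmetry of the spectrum of $H$, which leaves room for a second polynomial. It gives no information about $G(n,1/2)$. Three questions seem natural.

\begin{question}
Does Theorem~\ref{main} hold with $s=0$? More generally, are almost all graphs with exactly one odd cycle DS?
\end{question}

\begin{question}
Are almost all bipartite graphs DS, or at least determined by their generalized spectrum?
\end{question}

\begin{question}
Is there $\varepsilon>0$ such that at least $2^{(1/4+\varepsilon)n^2}$ graphs on $n$ vertices are DS for all large $n$?
\end{question}

For Question~1, the missing ingredients are Lemma~\ref{force} for short paths and Corollary~\ref{rooted} for arbitrary part sizes and roots. For the first part of Question~2 and for Question~3, one apparently has to control orthogonal similarities that are not rational.

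\begin{thebibliography}{99}
\bibitem{BH} A.E. Brouwer, W.H. Haemers, \emph{Spectra of Graphs}, Springer, 2012.
\bibitem{CMMM} M. Campos, L. Mattos, R. Morris, N. Morrison, On the singularity of random symmetric matrices, Duke Math. J. 170 (2021) 881--907.
\bibitem{CS} L. Collatz, U. Sinogowitz, Spektren endlicher Grafen, Abh. Math. Sem. Univ. Hamburg 21 (1957) 63--77.
\bibitem{vDH} E.R. van Dam, W.H. Haemers, Which graphs are determined by their spectrum?, Linear Algebra Appl. 373 (2003) 241--272.
\bibitem{EKR} P. Erd\H os, D.J. Kleitman, B.L. Rothschild, Asymptotic enumeration of $K_n$-free graphs, in: Colloquio Internazionale sulle Teorie Combinatorie (Rome, 1973), Tomo II, 1976, 19--27.
\bibitem{GP} Hs.H. G\"unthard, H. Primas, Zusammenhang von Graphentheorie und MO-Theorie von Molekeln mit Systemen konjugierter Bindungen, Helv. Chim. Acta 39 (1956) 1645--1653.
\bibitem{GWL} S. Guo, W. Wang, L. Li, Generalized spectral characterization of signed bipartite graphs, arXiv:2505.12446.
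\bibitem{Hae} W.H. Haemers, Are almost all graphs determined by their spectrum?, Not. S. Afr. Math. Soc. 47 (2016) 42--45.
\bibitem{JWZ} Y. Ji, W. Wang, H. Zhang, Generalized spectral characterization of signed trees, arXiv:2310.00846.
\bibitem{KK} I. Koval, M. Kwan, Exponentially many graphs are determined by their spectrum, Q. J. Math. 75 (2024); arXiv:2309.09788.
\bibitem{LVW} N. Lvov, A. Van Werde, On the satisfaction frequency of spectral characterization conditions, arXiv:2603.26932.
\bibitem{Mac} I.G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{NW} H.H. Nguyen, M.M. Wood, Random integral matrices: universality of surjectivity and the cokernel, Invent. Math. 228 (2022) 1--76.
\bibitem{Odl} A.M. Odlyzko, On subspaces spanned by random selections of $\pm1$ vectors, J. Combin. Theory Ser. A 47 (1988) 124--133.
\bibitem{Sch} A.J. Schwenk, Almost all trees are cospectral, in: \emph{New Directions in the Theory of Graphs}, Academic Press, 1973, 275--307.
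\bibitem{TV} T. Tao, V. Vu, Inverse Littlewood--Offord theorems and the condition number of random discrete matrices, Ann. of Math. 169 (2009) 595--632.
\bibitem{Ver} R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.
\bibitem{Wang} W. Wang, A simple arithmetic criterion for graphs being determined by their generalized spectra, J. Combin. Theory Ser. B 122 (2017) 438--451.
\bibitem{WX} W. Wang, C.-X. Xu, A sufficient condition for a family of graphs being determined by their generalized spectra, European J. Combin. 27 (2006) 826--840.
\bibitem{Wood} M.M. Wood, The distribution of sandpile groups of random graphs, J. Amer. Math. Soc. 30 (2017) 915--958.
\bibitem{Xiang} Z. Xiang, Almost all graphs are determined by their generalized spectrum, arXiv:2610.11047.
\end{thebibliography}

\end{document}
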